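\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ok}{O_\kappa}

\title{Optimal ancestry labels for trees and the golden ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the optimal size of an ancestry labeling scheme for $n$-node trees is $\lg n+(\varphi+o(1))\lg\lg n$, where $\varphi=1.618\ldots$ is the golden ratio. The best bounds known were $\lg n+2\lg\lg n+3$, due to Dahlgaard, Knudsen and Rotbart, and $\lg n+\lg\lg n-O(1)$, due to Alstrup, Bille and Rauhe. We improve both. The upper bound replaces intervals by their images under carefully chosen permutations. The lower bound holds for arbitrary encoders and decoders.
\end{abstract}

\section{Introduction}

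A \emph{labeling scheme}~\cite{KNR} gives every node of a graph a bit string, so that a query about two nodes can be answered from their two strings alone. Its size is the length of the longest string. In the \emph{ancestry problem} the graph is a rooted tree with $n$ nodes, and the query asks whether one node is an ancestor of the other. The problem arises in the indexing of XML documents~\cite{AAKMR}.

The classic solution labels a node by the interval that its subtree occupies in a depth-first traversal, and has size $2\lg n$~\cite{KNR}. This was reduced to $\lg n+O(\sqrt{\lg n})$ by Abiteboul et al.~\cite{AAKMR}, to $\lg n+4\lg\lg n+O(1)$ by Fraigniaud and Korman~\cite{FK}, and to $\lg n+2\lg\lg n+3$ by Dahlgaard, Knudsen and Rotbart~\cite{DKR}. Alstrup, Bille and Rauhe~\cite{ABR} proved a lower bound of $\lg n+\lg\lg n-O(1)$. To our knowledge neither of the last two bounds has been improved.

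Second-order terms have also been studied for other queries. For routing in trees the answer is $\lg n+\Theta((\lg\lg n)^2)$~\cite{GJL,Li}. For adjacency in graphs of bounded treewidth, Rotbart~\cite{Rot} recently obtained shorter labels by giving up the contiguity of subtrees. We give it up too, in a different way.

\subsection{Our contribution}

Let $\varphi=(1+\sqrt5)/2$, and let $U(n)$ be the least number of labels with which one decoder can handle all rooted trees with $n$ nodes.

\begin{theorem}\label{thm:main}
$U(n)=n(\lg n)^{\varphi+o(1)}$. Hence the optimal size of an ancestry labeling scheme is $\lg n+(\varphi+o(1))\lg\lg n$.
\end{theorem}

Our labels are sets and our decoder tests inclusion. So the smallest poset that contains every $n$-node rooted forest as an induced subposet also has $n(\lg n)^{\varphi+o(1)}$ elements. We do not determine the $o(1)$ term. Unlike~\cite{DKR}, we make no claim about running times.

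Here is an informal account of the constant, with $L\approx\lg n$. The scheme of~\cite{DKR} rounds each interval to relative precision $1/L$. It spends $\lg L$ bits on the order of magnitude of the length, and $\lg L$ bits on the leading digits. With sets other than intervals, the price of these digits drops by a factor $0.6$. But such sets are tailored to the size of the subtrees hanging off a path, and a node on the path must then name this size. Suppose that precision $L^{-\beta}$ has cost $a\beta\lg L$ bits, and that a part of the path of relative mass $L^{-\beta}$ carries subtrees of $L^\beta$ possible magnitudes. To reach precision $L^{-\tau}$ we either name the magnitude, for a total of $(a\beta+\beta)\lg L$ bits, or we keep intervals and the subtrees pay $(\tau-\beta)\lg L$ bits. Both amounts can equal $a\tau\lg L$ only if $a^2+a=1$.

Section~\ref{sec:frame} gives a framework for permuting intervals, Section~\ref{sec:upper} proves the upper bound, and Section~\ref{sec:lower} proves the lower bound. Heavy paths are from~\cite{ST}, and paying a small relative waste per light edge is the idea of~\cite{DKR}. Lemma~\ref{lem:stock} was suggested by the counting of partitions by Kane and Tao~\cite{KT}, and it uses a doubling argument for random subset sums in the style of Erd\H{o}s and R\'enyi~\cite{ER}. The lower bound is an induction over random trees with amplified failure probability. Li~\cite{Li} uses an induction of this kind for routing.

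\subsection{Preliminaries}

We write $\lg=\log_2$, $L=\lceil\lg n\rceil$ and $a=1/\varphi$, so that $a+a^2=1$. We always assume that $n$ is large. A node is its own ancestor, so the nodes of a tree get distinct labels.

For the upper bound we turn the tree $T$ into a binary tree with one leaf $\hat u$ for each $u\in T$. If $u$ has children, we combine their binary trees into one, and make $u$ a node with this tree and $\hat u$ as its children. The \emph{mass} $m(\cdot)$ of a node is the number of leaves below it. Of two siblings, one of smaller mass is \emph{light}, and $\hat u$ is light in case of a tie. The root and the light nodes are \emph{heads}. The \emph{path} of a head descends through non-light nodes to a leaf. The light children of the nodes on the path are its \emph{pendants}. We use the same name for a head and its path.

\section{A framework for permuted intervals}\label{sec:frame}

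Let $q$ be a power of two. We place the leaves, together with some dummies, in a list of length $q^\Lambda$. Each $u\in T$ gets an interval $I_u$ of the list, such that $u$ is an ancestor of $v$ iff $I_v\subseteq I_u$. For any permutation $A$ of the list, the sets $S(u)=A(I_u)$ have the same property. So $U(n)$ is at most the number of sets that arise in this way from all trees. The schemes of~\cite{KNR,DKR} use unpermuted intervals.

We build $A$ one \emph{digit} $k$ at a time, from $k=\Lambda-1$ down to $0$. A \emph{$k$-block} is an interval $[iq^k,(i+1)q^k)$, which we identify with $i$. The $q$ blocks that form a $(k+1)$-block are a \emph{group}. For each digit we choose a permutation $\pi_k$ of the $k$-blocks. The \emph{offset} and the \emph{address} of block $i$ are
\[
o_k(i)=\pi_k(i)\bmod q,\qquad A_k(i)=q\,A_{k+1}(\lfloor\pi_k(i)/q\rfloor)+o_k(i),
\]
where $A_\Lambda(0)=0$. We take $A=A_0$.

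The permutation $\pi_k$ is made of \emph{operations}. An operation has a \emph{pool}, which is a set of whole groups, and some \emph{dumps}, which are intervals of blocks. The pool is partitioned into one share per dump, and each dump is mapped increasingly onto its share. All pools are disjoint, and so are all dumps. Blocks in dumps are \emph{moved}. The others are \emph{kept}, and are mapped increasingly onto the blocks outside the pools. Thus a kept block $i$ satisfies
\begin{equation}\label{eq:offset}
o_k(i)\equiv i-\#\{\text{moved blocks to the left of }i\}\pmod q .
\end{equation}
The offset of a \emph{position} is the offset of the first kept block that starts at or after it.

By~\eqref{eq:offset}, we can give a position offset $0$ by choosing the lengths of dumps. An interval has two ends, and so has $q^2$ possible pairs of offsets. The next lemma lets us trade these for $q^{1.6}$ possible subsets of a pool.

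\begin{lemma}\label{lem:stock}
Fix $B$ and let $q\to\infty$. For each $t<B$ there is an interval, the \emph{stock} of depth $t$, whose length is a multiple of $q$ and is $O(q\lg q)$, such that the following holds. Take a binary tree of depth at most $B$. Give each internal node $v$ its own copy of the stock of its depth, and a residue $\delta_v$ modulo $q$. Then each stock can be divided among the leaves below its node so that:
\begin{enumerate}
\item the total length received below the first child of $v$ is congruent to $\delta_v$;
\item each leaf receives $O_B(\lg q)$ intervals, whose ends modulo $q$ lie in a fixed set of size $q^{o(1)}$;
\item for every node $v$, the part of the stocks of its proper ancestors that goes below $v$ is one of $q^{1.6}$ fixed sets, and one of $q^{1+o(1)}$ fixed sets if $v$ is a child of the root.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\xi>0$ and let $\nu=2\lfloor(1-\xi)(\lg q)/2\rfloor$. The stock of depth $0$ has $\nu$ \emph{atoms} and the others have $\nu/2$. Atoms are intervals with independent uniform lengths in $\{1,\dots,q\}$. Each stock also has a filler, which makes its length a multiple of $q$, and a corrector of length $q$.

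Let $X$ be a set of atoms with $1-\frac32\xi\le|X|/\lg q\le1-\frac12\xi$. Reveal their lengths one at a time, and let $Z$ be the current set of subset sums modulo $q$. For the next length $w$ we have $\mathbb E|Z\cap(Z+w)|=|Z|^2/q$. So $|Z|$ grows by a factor of at least $2-1/\lg q$, except with probability $q^{-\xi/2}\lg q$. The probability of $R$ such failures is at most $(q^{-\xi/2}\lg^2q)^R$, and there are at most $q^B$ sets $X$. So for a large constant $R$, we can fix the lengths such that every $X$ has at least $2^{|X|-R-1}$ subset sums.

Call a subset of $X$ \emph{balanced} if, for each stock, it contains half of the atoms of $X$ from that stock, up to an error of $\nu^{2/3}$. Only $o(2^{|X|})$ subsets are unbalanced, so the balanced ones have at least $q^{1-2\xi}$ sums. A random set $Y$ of residues, of density $q^{3\xi-1}$, misses a given set of $q^{1-2\xi}$ residues with probability at most $e^{-q^\xi}$. So we can fix $Y$, with $|Y|\le2q^{3\xi}$, such that for every $X$ each residue is a balanced sum plus an element of $Y$.

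Now go down the tree. Let $X$ be the set of atoms that $v$ inherits, together with the atoms of its own stock. The first child gets a balanced subset of $X$, a prefix of the corrector of $v$ with length in $Y$, and all fillers and older corrector pieces that $v$ holds. The second child gets the rest. By induction, a node inherits a fraction $2^{-j}+o(1)$ of the atoms of the stock $j$ levels above it. Hence $|X|=(1+o(1))\nu$, and we can satisfy~1.

Let $h$ be the binary entropy. A node of depth $t$ can inherit $2^{(c_t+o(1))\nu}$ different sets of atoms, where $c_t=h(2^{-t})+\frac12\sum_{j=1}^{t-1}h(2^{-j})$. We have $c_1=1$. Using $h(x/2)\ge h(x)/2$ and then $h(x)\le x\lg(e/x)$,
\[
c_t\le\tfrac12\sum_{j\ge1}h(2^{-j})\le\tfrac12\Big(1+h(\tfrac14)+\sum_{j\ge3}2^{-j}(j+\lg e)\Big)<1.59 .
\]
The correctors and fillers contribute a factor $O_B(|Y|^B)$. Letting $\xi$ tend to $0$ slowly gives~2 and~3.
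\end{proof}

\section{The upper bound}\label{sec:upper}

\begin{theorem}\label{thm:upper}
For every fixed integer $\kappa\ge10$ we have $U(n)\le nL^{\varphi+O(1/\kappa)}$.
\end{theorem}

Let $D=\kappa^3$, let $q$ be the least power of two with $q^{D-5}\ge L$, and let $C=\lg^3q$. In this section $O(\cdot)$ hides absolute constants, while $\Ok(\cdot)$ and the word \emph{bounded} allow dependence on $\kappa$. The \emph{rank} of a head is $r(\cdot)=\lfloor\log_qm(\cdot)\rfloor$. Masses at least halve along light edges, so a leaf lies below $\Ok(\lg q)$ heads with ranks in any range of bounded length.

\subsection{The layout}

Let $H$ be a head of rank $r\ge\kappa$. We cut its path into \emph{runs}. Run $0$ is empty, but we put $M_0=q^{r-D}$. If $q^{\kappa^2}M_{i-1}>q^{r-\kappa}$, then run $i$ is the whole rest of the path. Otherwise it takes pendants until their mass $M_i$ reaches $q^{\kappa^2}M_{i-1}$. There are at most $\kappa+1$ runs, and the last has mass at least $m(H)/3$. A head of rank below $\kappa$ has a single run.

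Within the interval of $H$, odd runs are laid out from the left end inwards, and even runs from the right end inwards. At any point of the path, the rest of the path occupies an interval. Its \emph{near end} is on the side of the current run, and its other end is its \emph{far end}. The \emph{inner} end of a pendant faces the rest of the path, and its other end is its \emph{outer} end.

If $r\ge\kappa$, we put a \emph{marker} before each run. It stands both at the end of the previous run and at the start of its own. Markers and pendants are the \emph{items} of $H$. Every item will get a \emph{wall}: a number of dummies inserted on the path just before it and just after it (only after it, for the first marker). Lengths and distances count dummies, but masses do not.

For a leaf $u$ of $T$ let $I_u=\{\hat u\}$. For any other $u$, on the path $H$, let $I_u$ be the interval of the rest of the path just before $\hat u$. If $r(H)>D$, we extend $I_u$ at its far end, into the wall of the marker there, up to the next multiple of $q^{r(H)-D}$. Inclusion of these intervals represents ancestry.

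\paragraph{Types at a digit.}
Fix a digit $k$. A head is \emph{small} if its rank is below $k+\kappa$, \emph{huge} if its rank exceeds $k+D$, and \emph{large} otherwise. A marker has the type of its path. The items that are not small cut a path that is not small into \emph{stretches}. Each stretch is an interval of the list.

The \emph{index} of a pendant is the number of light nodes of the same rank that hang from proper ancestors of its parent. A large pendant is a \emph{break} if its index is congruent to $k$ modulo $D+1$. A pendant is a break for at most one digit. Going down the tree, we meet a break at least once in every $(D+1)^2$ branchings with a large light child.

We now declare, from the root down, each large head to be either \emph{treated} or \emph{raw}. Treated heads and huge heads are \emph{regular}. A large root is raw, and so is every large pendant of a raw path. For a regular path $H$ put
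\[
\mu_H(k)=\kappa+\lfloor\varphi\log_q(r(H)-k)\rfloor .
\]
We use the same notation for raw paths, and note that $\mu_H(k)=\kappa$ whenever $H$ is large. A large item of a regular path $H$ is \emph{natural} if it is a marker, or a pendant of rank at least $k+\mu_H(k)$. The breaks separate the other large items of $H$ into \emph{packs}, which have bounded size. Natural items are treated. So is every member of a pack that contains a natural item or is next to a natural break. The remaining large pendants are raw.

An item is \emph{live} at $k$ if it is a treated item of a regular path or a large item of a raw path. If $H$ has a live item at $k$, then $\mu_H(k)\le D$. Let $t(H)$ be the number of digits at which $H$ is raw.

\begin{lemma}\label{lem:raw}
The sum of $q^{a\,t(H)}$ over the heads $H$ above a given leaf is $\Ok(L\lg q)$.
\end{lemma}

\begin{proof}
Suppose $t(H)>0$. Let $k$ be the least digit at which $H$ is raw, and let $d$ be the highest head at or above $H$ that is raw at $k$. If $d$ is the root, then $q^{a\,t(H)}\le q^{aD}\le L$. Otherwise $d$ is a pendant of a regular path $H'$ and is not natural. Then $t(H)\le r(d)-\kappa-k+1\le\mu_{H'}(k)-\kappa$, so $q^{a\,t(H)}\le r(H')-r(d)+D$. Each $d$ accounts for $\Ok(\lg q)$ heads $H$, since $r(H)\ge r(d)-D$. Finally, the differences $r(H')-r(d)$ sum to at most $L$.
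\end{proof}

\subsection{The walls}

A \emph{chain} on $H$ is a sequence $(P_1,k_1),\dots,(P_s,k_s)$ with $r(H)=k_0>k_1>\dots>k_s$, where $P_i$ is an item of $H$ that is live at $k_i$, and the mass between $P_i$ and $P_{i+1}$ is at most $2q^{k_i+4}$. Its \emph{weight} is $\sum_i\ell_i$, where
\[
\ell_i=\min\{k_{i-1}-k_i,\ \mu_H(k_i)-4\}.
\]

The \emph{special points} of digit $k$ are the positions, in the list without dummies, of the ends and markers of the large heads. A window of length $W$ contains at most $C(1+W/q^{k+\kappa})$ of them. Let $R=3D^2$. An item that is large at $k$ is \emph{deep} at $k$ if one of its positions is within $q^{j+5}$ of a special point of digit $j$, for at least $2D+2$ digits $j\in(k,k+R]$.

Each item gets the shortest wall that obeys three rules.
\begin{itemize}
\item[(W1)] A pendant of rank $r>D$, or a marker of a head of rank $r>D$, has a wall of at least $q^{r-D+3}$.
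\item[(W2)] If a chain on $H$ has weight above $D-a\,t(H)$ and no proper prefix does, then $P_s$ has a wall of at least $q^{k_s+4}$.
\item[(W3)] An item that is deep at $k$ has a wall of at least $q^{k+4}$.
\end{itemize}
In particular the wall of a pendant is much shorter than the pendant.

\begin{lemma}\label{lem:pad}
The interval of a head $d$ has length $(1+o(1))m(d)$, uniformly in $d$.
\end{lemma}

\begin{proof}
Write $m=m(d)$. Rule (W1) adds $\Ok(mLq^{3-D})=o(m)$ dummies.

For (W2), consider the ways to extend a chain that ends in $(P,k)$ by one pair $(P',j)$, of weight $\ell$. We claim that $\sum q^{j+\ell}=\Ok(q^k)$. Give each pair a \emph{source}. This is $P'$ itself if the path is raw at $j$ or $P'$ is natural, and otherwise a natural item in or next to the pack of $P'$. An item is the source of boundedly many pairs, and a pendant source has mass at least $q^{j+\ell+4}$. So the pendant sources other than $P$ that lie entirely within mass $2q^{k+4}$ of $P$ contribute $\Ok(q^k)$. For each $j$, only boundedly many pairs have any other source, and they have $\ell\le\min\{k-j,D\}$. This proves the claim. In the same way, the sum over first pairs is $\Ok(m(H))$.

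The chains in (W2) have at most $D+1$ pairs, so the sum of $q^{k_s+\text{weight}}$ over them is $\Ok(m(H))$. Their walls therefore have total length $\Ok(m(H)q^{4-D+a\,t(H)})$. By Lemma~\ref{lem:raw}, the sum over all $H$ inside $d$ is $\Ok(mq^{4-D}L\lg q)=o(m)$.

For (W3), a digit $k\ge r(d)-R-7$ has $O(Cmq^{-k-\kappa})$ large items inside $d$, whose walls are negligible. For a lower digit $k$, a deep item yields digits $j_1>\dots>j_D>j_{D+1}=k$ with gaps at least $2$ and $j_1\le k+R$. It also yields a special point of each digit $j_i$, within $2q^{j_{i-1}+5}$ of the previous one, the last being a position of the item. There are at most $2Cmq^{-j_1-7}$ choices for the first point and $2Cq^{j_{i-1}-j_i-2}$ for each later one. So there are $\Ok(C^{D+1}mq^{-k-7-2D})$ deep items, and their walls have total length at most $mq^{-D}$. Summing over $k$ gives $o(m)$.
\end{proof}

We may therefore take $2n\le q^\Lambda<2qn$, filling up the list with dummies.

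\subsection{The permutations}

Fix a digit $k$, and round positions down to multiples of $q^k$. A stretch is \emph{long} if its length is at least $q^{k+4}$, and \emph{short} otherwise. The last stretch of a path is long, and by (W1) so is every stretch next to a huge item. A long stretch has an \emph{entry} and an \emph{exit}. These are places for dumps, at distance between $q^{k+2}$ and $q^{k+3}$ from its upper and lower end respectively. The \emph{sink} of a large head is the entry of the first long stretch on its path.

We create operations by walking down the paths. Apart from the repairs defined below, each operation is a binary tree as in Lemma~\ref{lem:stock}. Its pool consists of the stocks, and its leaves are its dumps. During the walk, a \emph{branch} of this tree is \emph{open} until it splits or ends in a dump. Each split has a \emph{target}, a position that will get offset $0$.

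\paragraph{Regular paths.}
At most one branch is open at a time. A huge path starts with none.
\begin{itemize}
\item At a long stretch, the open branch, if any, ends at the entry. If the next item is treated, we start a new operation and split it. One branch ends at the exit, the other stays open, and the target is the lower end of the stretch.
\item At a break, the open branch, if any, ends at the sink of the break. We start a new operation if the break is treated, or if it is followed by a short stretch and a treated item.
\item At a treated pendant, and at a break where an operation has just started, the open branch splits. The target is the inner end of the pendant. One branch continues down the path. The other becomes the open branch at the top of the pendant if the pendant is treated, and ends at its sink otherwise.
\end{itemize}
By the definition of packs, a branch is open at every treated item, and none is open at a raw pendant other than a break. An operation passes no break after its start, so its depth is at most $B=(D+1)^2+2$.

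\paragraph{Raw paths.}
Each of the two sides is \emph{free} or \emph{fixed}, and a fixed side carries at most one open branch. The root and the raw pendants of regular paths start with two free sides.
\begin{itemize}
\item A long stretch ends all open branches at its entry, and frees its own side.
\item A large pendant takes over, at its outer end, the state and the open branch of the current side. The current side becomes free, and so does the inner side of the pendant.
\item There is one addition. Let $X$ be the last long stretch or large pendant of a run other than the last run. At $X$ we start an operation with a single split, whose target is the end of $X$ that faces the rest of the path. One branch stays open on the current side, which becomes fixed. If $X$ is a stretch, the other branch ends at its exit. If $X$ is a pendant, the other branch stays open on the inner side of $X$, which becomes fixed.
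\end{itemize}

\paragraph{Repairs.}
Consider a short stretch that is next to a treated item of a regular path, or lies on a fixed side of a raw path. If it has $\ell>2C^2$ blocks, we add an operation, called a \emph{repair}, whose pool is one group cut into pieces of lengths $1,2,4,\dots,q/2$ and $1$. One dump has $(\ell-2C^2)\bmod q$ blocks, lies $C^2$ blocks from the upper end of the stretch, and gets the pieces given by the binary expansion of its length. The other dump is at the sink of an adjacent large pendant, or at the sink of the path itself if both ends of the stretch are markers.

\paragraph{Owners.}
Every operation has a large head as its \emph{owner}. A repair is owned by the head whose sink it uses. An operation started on a path $H$ is owned by $H$ if $H$ is raw or the operation reaches a marker of $H$. Otherwise it is owned by the heaviest pendant of $H$ that it enters. A head $d$ owns boundedly many operations per digit, and their dumps are within distance $\Ok(m(d))$ of $d$.

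Call a position \emph{aligned} if its offset is within $C^3$ of $0$ modulo $q$.

\begin{lemma}\label{lem:align}
The residues in Lemma~\ref{lem:stock} can be chosen so that all targets have offset $0$. Then the far end is aligned throughout a treated path, and on a raw path whenever its side is fixed. At an end of a large item, the near end is aligned if the path is regular and a branch is open, or if the path is raw and the current side is fixed.
\end{lemma}

\begin{proof}
The repairs are already determined. Take the other operations in top-down order of their starting points. The dumps of such an operation lie in an interval with no earlier target in its interior, and their total length is a multiple of $q$. By~\eqref{eq:offset} they do not disturb earlier targets. Within the operation, take the splits from the top down. The target of a split separates the dumps of its two branches. The total length of the other dumps to its left is already known modulo $q$. So some residue gives it offset $0$.

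A short stretch contains no dump other than that of its repair. So for the stretches considered for repair, the offsets of the two ends differ by at most $2C^2$. By induction along the walks, every end named in the lemma is joined to a target by a sequence of such stretches. They lie on a nested sequence of paths, all but possibly the first of them large, with boundedly many on each. So there are $\Ok(\lg q)$ of them.
\end{proof}

We put the dumps of an entry or exit side by side, at a place where the next kept block has offset $0$. This is possible by~\eqref{eq:offset}, and it changes none of the offsets above. Every dump is at least $C^2$ blocks away from the ends of all stretches.

\paragraph{Pools.}
For a head $d$ of rank at least $\kappa$, let $\sigma$ be the largest power of two that is at most $m(d)/C^3$, and let $\rho=\lfloor\log_q\sigma\rfloor\in\{r(d)-1,r(d)\}$. Once $\pi_\rho$ is fixed we choose a $\rho$-block as the \emph{anchor} of $d$, taking the heads from the top down. At a digit $j\le\rho$, the \emph{position} of the anchor is that of the $j$-block with the first address inside it. We require:
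\begin{itemize}
\item[(A1)] the anchor lies in the middle half of $d$, and its address is a multiple of $\sigma/q^\rho$;
\item[(A2)] for every head above $d$ of rank at most $r(d)+D$, the new anchor is at distance at least $m(d)/128$ from the position of that head's anchor, and its address is not among the $C^2$ addresses of $\rho$-blocks starting from there.
\end{itemize}
At digit $k$, \emph{slot} $s$ of an anchor consists of the groups with addresses $sC,\dots,sC+C-1$, counted from the start of the anchor. The operations owned by $d$ take their pools from the beginnings of slots $1,2,\dots$ of its anchor.

\begin{lemma}\label{lem:pool}
The anchors can be chosen, and the following holds for each digit $k$.
\begin{enumerate}
\item The pools are disjoint. Each lies inside its owner $d$, at distance at least $m(d)/8$ from its ends.
\item Every kept block satisfies $|\pi_k(i)-i|\le Cq$.
\item For each head $H$, boundedly many pools owned by $H$ or by heads above $H$ come within distance $Cq^{k+2}$ of $H$.
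\end{enumerate}
\end{lemma}

\begin{proof}
We use downward induction on the digit. The slots of an anchor for lower digits lie in its slot $0$. Together with (A1) and (A2), this shows that pools of one digit are disjoint. It also shows that, below the digit $\rho$ of an anchor, its start and its future pools never lie in a pool. So they are images of kept blocks. By~2, the position of an anchor therefore changes by at most $2Cq^j$ after digit $j$, and a pool of digit $k$ lies within $2Cq^{k+2}$ of this position. This gives~1.

For~2, only operations with dumps or pool on both sides of $i$ matter. They start on the paths of the large heads containing $i$ or of the lowest huge head containing $i$, and there are boundedly many per path. So there are $\Ok(\lg q)$ of them, each with $\Ok(q\lg q)$ blocks.

The anchors of nested heads $d'\supset d''$ with $r(d')\le r(d'')+D$ stay at distance at least $m(d'')/256$. So if several such anchors lie in a window of length $W$, all but the heaviest of their heads have mass at most $256W$. This gives~3. It also shows that, when we choose the anchor of $d$, at most $10$ of the anchors in (A2) lie within $m(d)/128$ of $d$. So the distance condition leaves a part of the middle half of length at least $m(d)/4$.

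The head $d$ is shorter than $2q^{\rho+2}$. Each of $\pi_\rho,\pi_{\rho+1},\pi_{\rho+2}$ has $\Ok(C\lg q)$ discontinuities near it, and pools have consecutive addresses. So $d$ splits into at most $C^2$ intervals on which $A_\rho$ is a translation. This leaves at least $C^3/5$ blocks satisfying (A1) and the distance condition. The rest of (A2) excludes only $\Ok(C^2\lg q)$ of them.
\end{proof}

\subsection{Counting the sets}

The leaves of $T$ give at most $q^\Lambda$ sets. Fix any other $u\in T$, on the path $H$. Let $x$ and $y$ be the near and far end of $I_u$, and let $r=\lfloor\log_q|I_u|\rfloor\le r(H)+1$.

Put $x_0=x$. Let $\tilde x_k$ be the image under $\pi_k$ of the first kept block at or after $x_k$, and let $x_{k+1}=\lfloor\tilde x_k/q\rfloor$. Define $y_k$ and $\tilde y_k$ likewise. Then $x_k$ is within $3C$ of $x/q^k$, and similarly for $y_k$.

Let $J_k$ be the set of $k$-blocks between $x_k$ and $y_k$. The set $\pi_k(J_k)$ is the symmetric difference of the interval between $\tilde x_k$ and $\tilde y_k$ with one subset of each pool. Call an operation \emph{visible} if its subset is nonempty. The \emph{record} of digit $k$ lists:
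\begin{itemize}
\item the offsets of $x_k$ and $y_k$, both as positions and as blocks;
\item the slots and the subsets of the visible operations.
\end{itemize}
Then $A_k(J_k)$ is determined by $A_{k+1}(J_{k+1})$, the record, and the addresses of $x_{k+1}$, of $y_{k+1}$ and of the anchors of the visible operations. The address of $y_{k+1}$ is not needed if $y_k$ has offset $0$. For $k=r+1$ we do not need $A_{k+1}(J_{k+1})$, because $|J_k|<q$ and so its kept blocks are mapped into the groups $x_{k+1}$ and $y_{k+1}$. Hence the records of digits $0,\dots,r+1$ and these addresses determine $S(u)$.

Call a digit $k$ \emph{active} if some item of $H$ that is live at $k$ is at distance less than $q^{k+4}$ from $x$, measured along the path. The active digits, with these items, form a chain. By (W2) its weight satisfies
\begin{equation}\label{eq:weight}
\textstyle\sum_i\ell_i\le D-a\,t(H).
\end{equation}
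In particular at most $D$ digits are active. Let $c_k=1$ if $k$ is not active. If $k$ is active, let $c_k=1.6$ if $H$ is regular at $k$, and $c_k=2$ if $H$ is raw at $k$.

\begin{lemma}\label{lem:record}
If $k<r(H)-D$, then $y_k$ is a kept block of offset $0$. If moreover $k$ is not active, then $x_k$ is kept and no operation is visible. For every other digit $k\le r+1$, boundedly many operations are visible and the record has $q^{c_k+e_k+o(1)}$ possible values. Here the $e_k$ are nonnegative integers with sum $O(\kappa^2)$.
\end{lemma}

\begin{proof}
Let $k<r(H)-D$. Then $y$ is a multiple of $q^{k+1}$ and lies in the wall of a huge marker, beyond all dumps of its stretch. No open branch passes a huge item, so no operation has parts on both sides of $y$. By induction $\pi_k$ fixes $y_k=y/q^k$. An operation can have parts on both sides of $x$ only if $x$ is within $q^{k+4}$ of a treated item. This proves the first two statements.

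Now take any other digit. Consider the visible operations that have all or none of their dumps in $J_k$. By Lemma~\ref{lem:pool} there are boundedly many. The subset of each is an interval of groups of its pool or the complement of one, so it has $q^{o(1)}$ values. Any single dump, even if $J_k$ contains only part of it, costs a factor $q^{O(1)}$ by Lemma~\ref{lem:stock}. We set aside four kinds of digits, and pay for their offsets and dumps with $e_k$.

(i) \emph{$H$ is small.} There are $O(\kappa)$ such digits. For each, $I_u$ lies in at most one stretch, and a stretch has $O(\kappa)$ dumps.

(ii) \emph{The sink of $H$ holds a dump because $H$ is a break or owns a repair.} There are $O(\kappa^2)$ such dumps over all digits. Indeed, $H$ is a break at most once, and each of its runs is repaired as a whole for at most four digits. Also, a repaired stretch next to $H$ contains no pendant of rank $k+4$ or more, so it stays the same down to digit $k+4-\kappa$. Hence each side of $H$ has at most four repairs in any $\kappa-4$ consecutive digits, and $H$ is large for fewer than $D$ digits.

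(iii) \emph{$k$ is active, and the distance from $x$ to one of the items bounding its stretch is in $[q^k,q^{k+4})$.} As in~(ii), each direction gives at most four such digits among any $\kappa-4$ consecutive ones. By~\eqref{eq:weight}, the active digits are covered by $O(D/\kappa)$ such ranges. Each of these digits involves $O(1)$ dumps or open branches besides those in~(ii).

(iv) \emph{$H$ is raw, $k$ is not active, and the far side is free.} Let $M$ be the number $M_i$ of the previous run, and let $W$ be the wall of the marker after that run. That run is a single short stretch, so $q^{k+4}>\max\{M,W\}$. The distance from the marker to $x$ is at least $q^{k+4}$ and at most $W+O(q^{\kappa^2+\kappa+1}M)$. This leaves $O(\kappa^2)$ digits.

At any remaining digit, the blocks $x_k$ and $y_k$ are kept. If $k$ is not active, no branch is open at $x$ and the far end is aligned, so only the offset of $x_k$ has more than $q^{o(1)}$ values. If $k$ is active, then $x$ is within one block of an end of an item, and Lemma~\ref{lem:align} applies. On a regular path, either no branch is open and we argue as before, or both ends are aligned and $J_k$ contains the dumps below one open branch. By Lemma~\ref{lem:stock} their shares have $q^{1.6+o(1)}$ values. On a raw path, each side is either free, with $q$ possible offsets, or aligned with at most one open branch, which has $q^{1+o(1)}$ values.
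\end{proof}

It remains to describe the addresses. Call a digit \emph{marked} if it lies in $[r-D-1,r+1]$, or is lower and active.

\begin{lemma}\label{lem:address}
Given the marked digits and the numbers $c_k,e_k$, the set $S(u)$ has at most $q^{\Lambda+\sum_k(c_k+e_k-1)+o(1)}$ possible values, where the sum is over the marked digits.
\end{lemma}

\begin{proof}
We find an address by following a \emph{thread} upwards through the digits. At a kept block, we write down the offset and continue with the group of its image. At a moved block, we write down its place in its slot, and the thread \emph{sleeps} until it wakes as the anchor of the owner, at most $D$ digits higher. The thread for the anchor of a visible operation starts asleep. Threads that reach the same block are merged.

If $x_k$ is kept, its thread continues with $x_{k+1}$. So one thread starts at $x_0$, new threads start only at marked digits, and the number of threads is bounded.

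Every thread stays near $x$ or $y$. An anchor that has just woken is within $C^4\sigma/q^k$ blocks of one of them, and its offset is a multiple of $\sigma/q^k$. Any other thread is within $C^5$ blocks. This follows by induction from Lemma~\ref{lem:pool}, because the parts of an operation are within $\Ok(m(d))$ of its owner $d$. Below digit $r-D-1$ all threads are near $x$, and above digit $r+1$ so is $y$.

Consider the maximal intervals on which $\pi_k$ is a translation. The offsets of their ends lie in a fixed set $\mathcal O\ni0$ of size $q^{o(1)}$. This holds by Lemma~\ref{lem:stock}, by the placement of dumps, and because repaired stretches have aligned ends. For two blocks at distance $\delta$, either their offsets differ by at most $\delta$ modulo $q$, or both offsets are within $\delta$ of $\mathcal O$. Take as reference the block $x_k$ or $y_k$ if $k\le r+1$, and otherwise an awake thread with the smallest distance bound. Given the offset of the reference, every other thread has $q^{o(1)}$ possible offsets. So a marked digit has $q^{c_k+e_k+o(1)}$ possible descriptions.

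An unmarked digit is of one of four kinds.
\begin{itemize}
\item It is \emph{busy} if some thread sleeps or wakes there. It has $q^{1+o(1)}$ descriptions.
\item Otherwise it is \emph{tight} if there are several threads and they are not mapped into one group. Then the offset of the reference is within $3C^5$ of $\mathcal O$, and there are $q^{o(1)}$ descriptions.
\item It is \emph{merging} if there are several threads and they are mapped into one group. There are $q^{1+o(1)}$ descriptions, and we continue with this group.
\item It is \emph{plain} if there is one thread. Below $r+1$ this thread is $x_k$, and there are exactly $q$ descriptions. At the first plain digit $k>r+1$ we write down the address, in one of $q^{\Lambda-k}$ ways, and stop.
\end{itemize}

We claim that every sequence of consecutive busy digits has bounded length. A busy digit is at most $D$ above a digit that is marked or has a moved thread. So a long sequence contains digits $k_1<\dots<k_{2D+3}\le k_1+R$ with moved threads. For each $i$, a dump of digit $k_i$ is within $O(C^4q^{k_i+1})$ of the leaf $\hat u$. This dump is within $q^{k_i+4}$ of a large item that bounds its stretch. Hence the item for $k_1$ is deep at $k_1$. But then (W3) puts the dump inside a wall, at distance at least $q^{k_1+2}$ from every leaf. This contradiction proves the claim.

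Thus each maximal sequence of busy and merging digits has bounded length, and it follows a marked or a tight digit. Plain digits continue until the next marked digit. Compare the count with a factor $q$ per digit. A marked digit and the sequence following it contribute an extra factor $q^{c_k+e_k-1+o(1)}$. A tight digit and the sequence following it contribute $q^{-1+o(1)}$. The sum over the number of tight digits after each marked digit is therefore a convergent geometric series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
There are at most $L$ choices for $r$. There are boundedly many choices for the numbers $\ell_i,c_k,e_k$ and for the active digits in $[r-D-1,r+1]$. Specify each lower active digit $k_i$ by its distance $g$ to the next marked digit above it. If $g>D$, then $\ell_i=\mu_H(k_i)-4\ge\varphi\log_qg+1$. So $g$ has $\Ok(q^{a(\ell_i-1)})$ possible values in every case.

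At an active digit we have $c_k-1\le a$ if $H$ is regular, and $c_k-1=a+a^2$ if $H$ is raw. By Lemmas~\ref{lem:record} and~\ref{lem:address} and by~\eqref{eq:weight}, the number of sets is at most
\[
L\,q^{\Lambda+a\sum_i\ell_i+a^2t(H)+O(\kappa^2)}\le L\,q^{\Lambda+aD+O(\kappa^2)}\le nL^{1+a+O(1/\kappa)} .\qedhere
\]
\end{proof}

\noindent\textbf{Description of the encoder:} Add leaves until the tree has $2^L$ nodes, and compute the sets $S(u)$ with $\kappa$ growing slowly with $L$. The label of $u$ is the index of $S(u)$ among all sets that arise from trees of this size. We pad the labels to a common length that is strictly increasing in $L$.

\medskip
\noindent\textbf{Description of the decoder:} Recover $L$ from the length of the labels, and the two sets from their indices. Report that $u$ is an ancestor of $v$ iff $S(v)\subseteq S(u)$.

\section{The lower bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
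For every fixed integer $K\ge1$ we have $U(n)\ge nL^{\varphi-(\varphi+K)\varphi^{-2K}-o(1)}$.
\end{theorem}

Fix a decoder. We may assume that it uses at most $2^{2L}$ labels. The notation of Section~\ref{sec:upper} is no longer in force, and constants may now depend on $K$. Put $\gamma=(\lg^3L)/L$ and $\delta=\varphi^{-2K}$. For $0\le i\le K$ put
\[
\beta_i=\varphi^{2i}\delta,\qquad p_i=\gamma^{\beta_i},\qquad \Theta_i=\gamma^{-\varphi(\beta_i-\delta)+i\delta}.
\]
Then $p_K=\gamma$, $\Theta_0=1$ and $\Theta_i\ge1$. Since $\varphi^2=\varphi+1$,
\begin{equation}\label{eq:golden}
\Theta_{i+1}p_{i+1}=\gamma^\delta\Theta_i\le\gamma^\delta p_i/p_{i+1}.
\end{equation}
Let $B_0=0$, and let $B_i=7^{K-i}$ for $i\ge1$. Let $C_0=0$ and $C_{i+1}=100(C_i+B_{i+1})$. Put $b_i=B_i\gamma/p_i$ and $c_i=C_i\gamma/p_i$. Both are $o(1)$ for $i<K$. Finally let $g=2\lceil700/\delta\rceil$, $N=2gL^2$ and $M=L^{20}$.

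\subsection{The hard trees}

A \emph{zone} is a rooted tree with a distinguished node, its \emph{foot}. The path from the root to the foot is its \emph{spine}. Zones are put \emph{in series} by making the root of each a child of the foot of the previous one.

We define a random zone for each \emph{phase} $i\le K$ and \emph{level} $j\ge0$. Let $m_j=(MN)^jm_0$, where $m_0$ is chosen later. If $j=0$ or $i=K$, the zone is a path with $m_j$ nodes. For $i<K$, the zone of level $j+1$ is a series of $M$ independent \emph{gadgets}, alternating with $M+1$ \emph{separators}. A separator is a path with $2gm_j$ nodes.

A gadget is made of $N$ \emph{cells}, which are independent zones of level $j$. Put $\sigma=\lceil p_{i+1}N\rceil$ and $W=\lceil p_iN\rceil$, so that $\sigma/W=O(\gamma^\delta)$ and $W=o(L^2)$. A \emph{strip} is a series of $\sigma$ cells of phase $i+1$. The gadget is a series of $g$ \emph{segments} of $2L^2$ cells each. Each segment independently draws uniform integers $t\in[1,L^2]$ and $w\in[W,2W)$, and consists of the following parts:
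\begin{enumerate}
\item $t$ cells of phase $i$ in series, followed by an \emph{upper} strip;
\item a \emph{pendant} hanging from the foot of the upper strip, made of a \emph{top} strip whose foot has the roots of $w$ cells of phase $0$ as children;
\item a \emph{lower} strip, also hanging from the foot of the upper strip, followed by the remaining cells in series, all of phase $i$.
\end{enumerate}
We number the cells of the gadget in this order. The choice of all $t$ and $w$ is the \emph{skeleton}.

Let $f_j=(1+\gamma)^j/(1+C_K)$, and let $J$ be the largest integer with $(1+\gamma)^J\le\Theta_K$. Then $J=O(L/\lg^2L)$, so $(MN)^J=n^{o(1)}$, and we can choose $m_0$ such that $n/8\le m_J\le n/4$. A zone of level $j\le J$ has at most $(1+2/L^2)^jm_j\le2m_j$ nodes.

A pair $(P,Q)$ of disjoint sets of labels \emph{hosts} a zone if the zone has a correct labeling that uses $P$ on the spine and $Q$ elsewhere. The pair is \emph{$\Delta$-good} for a random zone if it hosts it with probability at least $2^{-\Delta}$.

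\begin{lemma}\label{lem:induct}
If $j\le J$ and $(P,Q)$ is $M$-good for the zone of phase $i$ and level $j$, then
\begin{align}
|P|+|Q|&\ge f_jm_j(1-b_i),\label{eq:I}\\
\Theta_i|P|+|Q|&\ge f_jm_j(1+c_i).\label{eq:II}
\end{align}
\end{lemma}

If $j=0$ or $i=K$, this follows from $|P|\ge m_j$ and $b_K=1$. For the induction step, fix $i<K$ and $j<J$, assume the lemma for level $j$, and write $f=f_j$ and $m=m_j$.

\subsection{One gadget}

Given $(P,Q)$, define the \emph{weight} of a set $X$ of labels as $\lambda(X)=\Theta_i|X\cap P|+|X\cap Q|$. Let $E=g(4C_i+7B_{i+1})$.

\begin{lemma}\label{lem:gadget}
Let $(P,Q)$ be $\Delta$-good for the gadget of phase $i$ with cells of level $j$.
\begin{enumerate}
\item If $\Delta\le L^5$, then $\lambda(P\cup Q)\ge fmN(1+c_i-E\gamma)$. If also $i\ge1$, then $|P|+|Q|\ge fmN(1-b_i+2\gamma)$.
\item If $\Delta\le400\lg L$, then $\lambda(P\cup Q)\ge fmN(1+c_i+E\gamma)$.
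\end{enumerate}
\end{lemma}

\begin{proof}
Fix a labeling for every hosted outcome. From any set of hosted outcomes of probability at least $2^{-L^5}$ we construct an \emph{atlas}, as follows.

Fix the skeleton and the labels of the roots and feet of all cells, in the most likely way. This leaves probability at least $2^{-2L^5}$. The decoder now tells from a label in which cell it is used, and whether it is on the spine of that cell. As long as some label is used with positive probability less than $2^{-L^6}$, delete the outcomes that use it. At most $2^{2L}$ labels cause deletions, so some outcomes remain. For a cell $c$, let $P_c$ and $Q_c$ be the labels used on and off its spine in these outcomes, and let $A_c=P_c\cup Q_c$.

All these sets are disjoint, and $(P_c,Q_c)$ is $M$-good for $c$. The same holds if we use only the outcomes containing one given label, since they have probability at least $2^{-L^6}$.

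\emph{Part 1.} Apply Lemma~\ref{lem:induct} to the cells of an atlas. Use~\eqref{eq:II} for the cells of phase $0$ in the pendants, and~\eqref{eq:I} for the strips. For $i\ge1$, using~\eqref{eq:I} for the other cells gives
\[
\frac{|P|+|Q|}{fm}\ge N(1-b_i)+gWb_i-3g\sigma b_{i+1}\ge N(1-b_i+2\gamma).
\]
Next put $\omega=fm(1+c_i)$. By~\eqref{eq:II}, the cells of phase $i$ on the spine of the gadget have $\lambda(A_c)\ge\omega$. The lower bounds for the other cells fall short of $\omega$ by a total of at most
\[
fm\big(2gWc_i+3g\sigma(c_i+b_{i+1})\big)\le s,\qquad\text{where }s=fmNE\gamma .
\]
This proves part~1.

\emph{Part 2.} Suppose that $\lambda(P\cup Q)<N\omega+s$. Then in every atlas, any $z$ cells have total weight within $2s$ of $z\omega$, and the labels outside the atlas have weight at most $2s$. Note that $s=O(\sigma\omega)$, because $\gamma\le p_{i+1}$. Write $X\approx Y$ if $\lambda(X\mathbin\triangle Y)=O(\sigma\omega)$.

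Let $S(\ell)$ be the set of labels in $P\cup Q$ that the decoder declares to be descendants of $\ell$. In every atlas,
\begin{equation}\label{eq:shape}
S(\ell)\approx\emptyset\quad\text{for }\ell\in Q_c,\qquad\qquad S(\ell)\approx\bigcup_{c'\text{ below }c}A_{c'}\quad\text{for }\ell\in P_c .
\end{equation}
To see this, restrict to the outcomes that use $\ell$. The labels that they use in cells other than $c$ have total weight at least $(N-1)\omega-s$. On these labels the two sides of~\eqref{eq:shape} agree, because the decoder is correct.

Fix one atlas as a \emph{reference}, and let $R[x,y)$ be the union of its sets for the cells numbered $x,\dots,y-1$. Let $Z$ be the set of labels of $P\cup Q$ outside the reference. Then $|Z\cap P|\le2s/\Theta_i$ and $|Z\cap Q|\le2s$. With sufficiently large implied constants, define
\begin{align*}
Z_1(x)&=\{\ell\in Z\cap P:\ \lambda(S(\ell))=(N-x)\omega+O(\sigma\omega)\},\\
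Z_2(x,y)&=\{\ell\in Z\cap Q:\ S(\ell)\approx R[x,y)\}.
\end{align*}

Consider a random segment, whose pendant consists of the cells $x,\dots,y-1$. A label lies in $Z_1(x)$ for $O(\sigma)$ values of $x$. Since $y-x\ge W$ and $\sigma=o(W)$, it lies in $Z_2(x,y)$ for $O(\sigma^2)$ pairs. So $Z_1(x)$ and $Z_1(y)$ have expected size $O(\sigma fm\gamma/\Theta_i)$, and $Z_2(x,y)$ has expected size $O(\sigma fm\gamma\,p_{i+1}/p_i)$.

Call the segment \emph{generic} if these three sets have size at most $\sigma fmc_{i+1}/(2\Theta_{i+1})$, and the number of cells of its pendant differs from that of every reference pendant by more than a large constant times $\sigma$. By~\eqref{eq:golden} and Markov's inequality, a segment fails to be generic with probability $O(\gamma^\delta)$. The segments are independent, so more than $g/2$ of them fail with probability at most $L^{-401}$. Since $\Delta\le400\lg L$, there is an atlas in which at least $g/2$ segments are generic.

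We claim that in this atlas every generic segment has a strip whose spine labels all lie in one of $Z_1(x)$, $Z_1(y)$ and $Z_2(x,y)$. If the spine labels of the upper strip all lie in $Z$, then they lie in $Z_1(x)$ by~\eqref{eq:shape}. The same holds for the lower strip and $Z_1(y)$.

Otherwise these two strips have spine labels $\ell_1,\ell_2\in P$ that belong to the reference. There they are used on the spine of the gadget. Comparing weights in~\eqref{eq:shape} for the two atlases gives $S(\ell_1)\approx R[x,N+1)$ and $S(\ell_2)\approx R[y,N+1)$. So every spine label $\ell\in Q$ of the top strip satisfies
\[
S(\ell)\approx S(\ell_1)\setminus S(\ell_2)\approx R[x,y).
\]
If $\ell$ belonged to the reference, then by~\eqref{eq:shape} the set $S(\ell)$ would be close to $\emptyset$ or to a reference pendant. Both are impossible for a generic segment. Hence $\ell\in Z_2(x,y)$, and the claim follows.

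Now apply~\eqref{eq:II} to the cells of such a strip. Their total weight is at least
\[
\sigma fm(1+c_{i+1})-\Theta_{i+1}\sum_c|P_c|\ \ge\ \sigma fm(1+c_{i+1}/2).
\]
This exceeds the bound used in part~1 by at least $\sigma fmc_{i+1}/2$. The $g/2$ generic segments therefore add at least $gC_{i+1}fmN\gamma/4\ge3s$. So $\lambda(P\cup Q)\ge N\omega+2s$, a contradiction.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Lemma~\ref{lem:induct}]
Let $(P,Q)$ be $M$-good for the zone of phase $i$ and level $j+1$. We may assume that $|P|\le2f_{j+1}m_{j+1}$, as otherwise both inequalities hold. So $|P|$ is at most $L^{24}$ times the length of a separator.

In a labeled outcome, choose one node uniformly from each separator. Some tuple of $M+1$ labels is then used in the respective separators with probability at least $2^{-M}L^{-24(M+1)}$. Given this tuple, the decoder tells from a label in which gadget it is used. This yields disjoint pairs $(P_b,Q_b)$, with $P_b\subseteq P$ and $Q_b\subseteq Q$, one for each gadget $b$. The gadgets are independent, so these pairs are $\Delta_b$-good for numbers with $\sum_b\Delta_b\le40M\lg L$.

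Hence at most $M/10$ gadgets have $\Delta_b>400\lg L$, and at most $M/L^4$ have $\Delta_b>L^5$. Summing Lemma~\ref{lem:gadget} over the gadgets gives
\[
\Theta_i|P|+|Q|\ge fm_{j+1}\big(1+c_i+0.8E\gamma-O(L^{-4})\big)\ge f_{j+1}m_{j+1}(1+c_i),
\]
which is~\eqref{eq:II}. For $i=0$ this is also~\eqref{eq:I}. For $i\ge1$ we get
\[
|P|+|Q|\ge(1-L^{-4})fm_{j+1}(1-b_i+2\gamma)\ge f_{j+1}m_{j+1}(1-b_i).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The zone of phase $0$ and level $J$ has at most $n$ nodes, so it can always be labeled. Some label $z$ is given to its foot with probability at least $2^{-2L}$. Let $P$ be the set of labels that the decoder declares to be ancestors of $z$, and let $Q$ be the set of all other labels. Then $(P,Q)$ is $M$-good. By~\eqref{eq:I}, the number of labels is at least $f_Jm_J=\Omega(n\Theta_K)$. Finally, $\Theta_K=L^{\varphi-(\varphi+K)\delta-o(1)}$.
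\end{proof}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:upper} and~\ref{thm:lower} by letting $\kappa$ and $K$ tend to infinity.

\end{document}
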